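\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\numberwithin{equation}{section}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\F{\mathcal{F}}
\def\N{\mathcal{N}}
\def\eps{\varepsilon}

\begin{document}
\allowdisplaybreaks
\title{\Large\bf Critical exponents and $1$-stable fluctuation of branching random walk in a space-time random environment on a tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study branching random walks in an i.i.d.\ space-time random environment on a regular tree, in the boundary case and at the critical disorder. The derivative martingale tends to zero, and we construct the object that replaces it. The Seneta--Heyde exponent $1/2$ becomes $(1+\alpha/\varphi)/2$ and Bramson's coefficient $3/2$ becomes $1+\pi/(2\varphi)$, where $\alpha$ and $\varphi$ are angles of an explicit triangle. The latter coefficient takes every value in $(3/2,\infty)$, and the centered minimum converges in law. In contrast, the fluctuations around the limiting mass are always $1$-stable and of order $n^{-1/2}$.
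\end{abstract}

\section{Introduction}

Let $\{V(x):x\in\N(n)\}$ be the positions in generation $n$ of a branching random walk on $\R$ in the boundary case:
\begin{itemize}
\item[{\bf(A1)}] $\displaystyle \E\sum_{x\in\N(1)}e^{-V(x)}=1$ and $\displaystyle \E\sum_{x\in\N(1)}V(x)e^{-V(x)}=0$.
\end{itemize}
Put
\[
W_n:=\sum_{x\in\N(n)}e^{-V(x)},\qquad D_n:=\sum_{x\in\N(n)}V(x)e^{-V(x)},\qquad M_n:=\min_{x\in\N(n)}V(x).
\]
Under moment and non-lattice conditions, four theorems describe the front. The derivative martingale $D_n$ has a non-trivial limit $D_\infty$ (Biggins and Kyprianou \cite{BK}). The sequence $\sqrt n\,W_n$ converges in probability to a multiple of $D_\infty$ (A\"{i}d\'ekon and Shi \cite{AS}). The minimum satisfies
\[
\lim_{n\to\infty}\P\Big(M_n>\frac32\log n+a\Big)=\E\exp\{-Ce^aD_\infty\}
\]
(A\"{i}d\'ekon \cite{A}, after \cite{Br,HS}). Finally, $\sqrt n\,(D_\infty-D_n+\frac{\log n}{2}W_n)$ is asymptotically $1$-stable. This last theorem is due to Maillard and Pain \cite{MP} for branching Brownian motion and to Buraczewski, Iksanov and Mallein \cite{BIM} for branching random walk. Hou, Ren and Song \cite{HRS} extended it to finite-dimensional distributions, and \cite{MP2,CP} treat other functionals of branching Brownian motion.

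These theorems are regarded as the signature of one universality class, which also contains log-correlated Gaussian fields \cite{DRZ,Po}. Do they stand or fall together? We show that they do not. In a natural family of branching random walks in random environment, the first three are replaced by new laws with explicit, continuously varying exponents, while the $1$-stable fluctuation and its order are unchanged.

Here is the model. Let $\mathbb T$ be the rooted $d$-ary tree, $d\ge2$. Its vertices are called \emph{sites}. The non-root sites carry i.i.d.\ pairs $(\xi_u,\omega_u)$, the \emph{environment}, where $\xi_u\in\R$ and $\omega_u$ is a probability law on finite real sequences. A particle $x$ of generation $n$ occupies a site of depth $n$ and has a position $V(x)\in\R$. Initially there is one particle at the root, with position $0$. Given the environment, each particle $x$ does the following, independently of the others and independently for each child $u$ of its site. It samples $(\zeta_1,\dots,\zeta_N)$ from $\omega_u$ and sends to $u$ a \emph{cluster} of $N$ children with positions $V(x)+\xi_u+\zeta_i$.

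We write $\P$ for the joint law of the environment and the particles, $\F_n$ for the $\sigma$-field generated by both up to generation $n$, and $x_j$ for the ancestor of $x$ in generation $j$. We keep the notation $\N(n),W_n,D_n,M_n$ and assume {\bf(A1)}. Every particle has the same offspring law under $\P$. Hence $W_n$ and $D_n$ are martingales, and all first moments are those of an ordinary branching random walk in the boundary case. The only difference is that particles at the same site share their environment.

Define
\[
\mathsf m_u:=e^{-\xi_u}\,\omega_u\Big[\sum_ie^{-\zeta_i}\Big],\qquad V_1(u):=-\sum_{\emptyset<v\le u}\log\mathsf m_v .
\]
The mean of $W_n$ given the environment is $\sum_{|u|=n}e^{-V_1(u)}$, the normalized partition function of the directed polymer of Derrida and Spohn \cite{DS}. By \cite{KP} it has a positive limit (weak disorder) if and only if $\E(\mathsf m\log\mathsf m)<0$. We work at the critical disorder:
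\begin{itemize}
\item[{\bf(A2)}] $\E(\mathsf m\log\mathsf m)=0$.
\end{itemize}
We also assume the following regularity conditions.
\begin{itemize}
\item[{\bf(A3)}] $1\le N\le N_0$ for a constant $N_0$, and $\P(N\ge2)>0$. For every $\lambda>0$, $\E e^{\lambda|\xi|}<\infty$ and $\omega[\sum_ie^{\lambda|\zeta_i|}]$ is bounded by a deterministic constant.
\item[{\bf(A4)}] $\xi$ is independent of $\omega$, and its law is not supported by any set $a+b\mathbb Z$.
\end{itemize}

Branching random walks in space-time random environment on $\mathbb Z^d$ and their link with polymers were studied in \cite{BGK,Y,CY}, with emphasis on survival, growth and diffusivity. When the environment depends on time only, the derivative martingale was studied by Hong and Liang \cite{HL}. In that setting Mallein and Mi\l o\'s \cite{MM} found a logarithmic correction different from $3/2$, expressed through a non-explicit exponent. Kistler and Schmidt \cite{KS} obtained coefficients between $1/2$ and $3/2$ by reducing the number of branching levels. The correlations in our model are not hierarchical, a feature shared with the finite-level model of Bolthausen and Kistler \cite{BoK}.

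\section{Main results}

Assumptions {\bf(A1)}--{\bf(A4)} are in force throughout. For a particle $x$ at site $u$, put $V_1(x):=V_1(u)$ and $V_2(x):=V(x)-V_1(x)$. The many-to-one formula
\begin{equation}\label{mto}
\E\sum_{x\in\N(n)}e^{-V(x)}F\big((V_1(x_j),V_2(x_j))_{j\le n}\big)=\bE F\big((S^1_j,S^2_j)_{j\le n}\big)
\end{equation}
defines a planar random walk, which is centered by {\bf(A1)} and {\bf(A2)}. Let $S:=S^1+S^2$, and let $\sigma_1,\sigma_2,\sigma$ be the standard deviations of $S^1_1,S^2_1,S_1$. We have $\sigma_2>0$, because $\bE e^{S^2_1}=d\,\E(\mathsf mN)>1$. By {\bf(A4)}, $S^1_1$ has a non-constant summand independent of everything else. So the covariance matrix is non-singular, and $\sigma_1,\sigma_2,\sigma$ are the sides of a non-degenerate triangle.

Let $\varphi$ be the angle opposite to $\sigma$ and $\alpha$ the angle opposite to $\sigma_2$. Thus $-\cos\varphi$ is the correlation of $S^1_1$ and $S^2_1$. Set
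\begin{equation}\label{exponents}
p:=1+\frac{\alpha}{\varphi},\qquad \kappa:=1+\frac{\pi}{2\varphi}.
\end{equation}
For $z=(z_1,z_2)\in[0,\infty)^2$, define
\[
\Lambda(z):=\frac1{\sin\varphi}\Big(\frac{z_2}{\sigma_2}+e^{\mathrm i\varphi}\frac{z_1}{\sigma_1}\Big),\qquad h(z):=\operatorname{Im}\big(\Lambda(z)^p\big).
\]
For $z_1<0$, we give $h$ and $\partial_1h$ their values at $(0,z_2)$. The \emph{state} of $x\in\N(n)$ is $R(x):=(X(x),Y(x))$, where
\[
X(x):=V_1(x)+\min_{i\le n}V_2(x_i),\qquad Y(x):=V(x)-X(x).
\]
The substitute for the derivative martingale is
\[
H_n:=\sum_{x\in\N(n)}h(R(x))e^{-V(x)}.
\]

\begin{thrm}\label{thm1}
There are a random variable $H_\infty$, with $0<H_\infty<\infty$ almost surely, and a finite measure $\mu$ on $(0,\infty)\times[0,\infty)$, which depends only on $(\sigma_1,\sigma_2,\sigma)$ and satisfies $\mu(h)=1$, such that for every continuous $f$ of polynomial growth,
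\[
n^{p/2}\sum_{x\in\N(n)}f\Big(\frac{R(x)}{\sqrt n}\Big)e^{-V(x)}\longrightarrow\mu(f)H_\infty\quad\mbox{in probability}.
\]
In particular, in probability,
\[
H_n\to H_\infty,\qquad n^{p/2}W_n\to\mu(1)H_\infty,\qquad n^{(p-1)/2}D_n\to\mu(z_1+z_2)H_\infty .
\]
\end{thrm}

Thus $D_n\to0$, and $W_n$ is much smaller than $n^{-1/2}$. Nevertheless the fluctuation theorem of \cite{MP,BIM,HRS} survives. Let $(\mathcal X_t)_{t\ge0}$ be the spectrally positive $1$-stable L\'evy process with $\E e^{-\lambda\mathcal X_t}=e^{t\lambda\log\lambda}$, independent of $H_\infty$. Put $c_0:=\mu(\partial_1h)>0$ and
\[
A_{m,n}:=-n^{-1/2}\log\E\big(e^{-\sqrt nH_\infty}\,\big|\,\F_m\big).
\]

\begin{thrm}\label{thm2}
For $1\le a_1<\dots<a_r$ and bounded continuous $f:\R^r\to\R$,
\[
\E\Big(f\big(\sqrt n(H_\infty-A_{\lceil a_kn\rceil,n}),\,k\le r\big)\Big|\F_n\Big)\longrightarrow
\E\Big(f\big(\mathcal X_{c_0H_\infty/\sqrt{a_k}},\,k\le r\big)\Big|H_\infty\Big)
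\]
in probability. Moreover, $n^{1/2-\eps}(A_{n,n}-H_n)\to0$ in probability for every $\eps>0$.
\end{thrm}

\begin{thrm}\label{thm3}
There is $C^*\in(0,\infty)$ such that for all $a\in\R$ and $\mathcal A\in\bigcup_s\F_s$,
\[
\lim_{n\to\infty}\P\big(M_n>\kappa\log n+a,\ \mathcal A\big)=\E\big(\exp\{-C^*e^aH_\infty\};\,\mathcal A\big).
\]
\end{thrm}

We give two examples. First, let $\sigma_1^2=2\log d$ and $\sigma_2^2=2\log d'$ for an integer $d'\ge2$. Let $\xi$ have law $N(\sigma_1^2,\sigma_1^2)$, and let each cluster consist of $d'$ independent $N(\sigma_2^2,\sigma_2^2)$ points. Then $\varphi=\pi/2$, and $W_n$ is of order $n^{-1/2-\arctan(\sigma_2/\sigma_1)/\pi}$. For $d=d'$ this is $n^{-3/4}$.

Second, \emph{$\kappa$ takes every value in $(3/2,\infty)$}. Take $d=2$. Let $G$ be standard normal, and let $I$ be an independent, positive, bounded variable with mean $\log2$ and variance $v$. Given $r\in\R$, put $J=r(\log2-I)$ and choose $t>0$ such that $e^{t(G+J)}$ has mean $2$. Change the law of $(G,I)$ by the density $e^{t(G+J)}/2$. Let $\xi=tG$, and let $\omega$ be the law of two independent $N(\log2+I+tJ,\,2I)$ points. Then {\bf(A1)}--{\bf(A4)} hold, and
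\[
-\cos\varphi=\frac{rv}{\sqrt{(r^2v+1)(v+2\log2)}},
\]
which ranges over $(-1,1)$.

We have not tried to optimize {\bf(A3)}, and we do not expand the centering $A_{m,n}$ explicitly. The homogeneous walk corresponds to a degenerate triangle and is not covered by our assumptions.

The mechanism is as follows. If a particle makes $V_2$ small at time $i$, then all the sites descending from its site benefit from this. Among those sites, some make $V_1$ small at a later time $j$. So the right barrier condition is not $S_j>-K$ for all $j$, but
\[
S^1_j+S^2_i>-K\quad\mbox{for all } i\le j .
\]
This is the survival of a planar walk which is killed on one side of a wedge and obliquely reflected on the other. Its probability is of order $n^{-p/2}$. Time reversal gives the same condition with $S^1$ and $S^2$ exchanged, and hence a second exponent $\hat p$. Then $\kappa=(p+\hat p+1)/2$. For Theorem \ref{thm2}, we show that a truncated conditional mean of $H_\infty$ is approximately the Gaussian smoothing of a monotone function of the truncation level. It is therefore locally affine, and this forces the $1$-stable law.

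Several tools are borrowed. Functions of the form $\operatorname{Im}\Lambda^p$ appear in the work of Varadhan and Williams \cite{VW} on oblique reflection. An arctangent persistence exponent for two running maxima was found by Ben-Naim and Krapivsky \cite{BNK}. The passage from Brownian motion to random walk is in the spirit of Denisov and Wachtel \cite{DW}. Section \ref{s4} uses the truncated first moment method of Boutaud and Maillard \cite{BM}, and Section \ref{s6} adapts the path localization of \cite{A} to a barrier with two time indices.

\section{Preliminaries}

We write $f\lesssim g$ if $f\le Cg$, where $C$ depends only on the model and on parameters declared fixed. An event is \emph{negligible} if its probability is $O(n^{-q})$ for every $q$. The symbols $o_P$ and $O_P$ refer to convergence and boundedness in probability. Put $\mathbf e:=(1,0)$.

We use two classical results on centered random walks with exponential moments.
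\begin{itemize}
\item[(E)] (Einmahl \cite{E}.) Fix $\eps>0$. A planar walk can be coupled with a Brownian motion of the same covariance so that, outside a negligible event, the walk at time $j$ and the Brownian motion at time $t$ are within $n^\eps$ whenever $j,t\le n$ and $|t-j|\le1$.
\item[(S)] (Stone \cite{St}; see also \cite[Chapters 8 and 9]{Bo}.) Let $\tilde S$ be a real non-lattice walk, and let $\phi_n$ be the centered normal density with the variance of $\tilde S_n$. For fixed $a>0$, $\bP(\tilde S_n\in[y,y+a))$ is $O(n^{-1/2})$ uniformly in $y$, and equals $(a+o(1))\phi_n(y)$ uniformly in $|y|\le2n^{3/5}$.
\end{itemize}

\subsection{Spine decomposition}

Fix $n$. Define the law $\Q$ of the system with a distinguished particle $w_n$ by
\[
\E_\Q F(w_n)=\E\sum_{x\in\N(n)}e^{-V(x)}F(x),
\]
where $F$ may depend on the whole system. Let $w_j$ be the ancestors of $w_n$ and $u_j$ their sites. As in Lyons \cite{L}, the density factorizes over the generations. The site $u_j$ is a uniform child of $u_{j-1}$. The environment of $u_j$ and the cluster sent there by $w_{j-1}$ are jointly biased by $d\,e^{-\xi}\sum_ie^{-\zeta_i}$, and $w_j$ is chosen in this cluster with probability proportional to $e^{-\zeta_i}$. Let $\mathcal G$ be generated by all these data. Given $\mathcal G$, the other sites have their original environment law, and all other clusters are sampled from the environment as before.

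We identify $(V_1(w_j),V_2(w_j))$ with $(S^1_j,S^2_j)$. Let $\Delta_j$ be the maximum of $|S^1_j-S^1_{j-1}|$ and of $|V_2(y)-S^2_{j-1}|$ over $y$ in the cluster of $w_j$. We regard $\Delta_j$ as part of the $j$th step of the walk. The steps are i.i.d., and $\Delta_1$ has all exponential moments by {\bf(A3)}. Put $\Delta_j^*:=\max_{i\le j}\Delta_i$ and $\Delta_0^*:=0$.

For $i\le j<n$, let $\mathcal C_{i,j}$ be the set of particles of generation $j+1$ whose site is a sibling of $u_{j+1}$ and whose last ancestor on the spine is $w_i$. Given $\mathcal G$ and $\F_{j+1}$, the descendants of each of them evolve as under $\P$. Let $\mathcal C_{i,n}$ be the set of particles at $u_n$ whose last ancestor on the spine is $w_i$. Every particle of generation $n$ belongs to, or descends from, exactly one set $\mathcal C_{i,j}$.

\begin{lemma}\label{twopoint}
For fixed $q\ge0$ and all $0\le i\le j\le n$,
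\[
\E_\Q\Big(\sum_{y\in\mathcal C_{i,j}}(1+|V(y)|)^qe^{-V(y)}\Big|\mathcal G\Big)\lesssim\big((1+j)(1+\Delta^*_j)\big)^q\exp\big\{\Delta_{i+1}1_{\{i<j\}}-S^1_j-S^2_i\big\}.
\]
\end{lemma}
\textbf{Proof:} If $i<j$, then $y_{i+1}$ is one of at most $N_0$ particles with $|V_2-S^2_i|\le\Delta_{i+1}$. Until generation $j$, the ancestors of $y$ stay on the sites of the spine. Given the environment, each such step preserves the mean of $\sum e^{-V_2}$. If $j<n$, the last step multiplies the mean of $\sum e^{-V}$ by $(d-1)/d$. This proves the case $q=0$. Under these weights, the increments that are not $\mathcal G$-measurable have uniformly bounded moments by {\bf(A3)}, and the others are $O(\Delta_j^*)$. The general case follows.
\hfill$\Box$

\subsection{Brownian motion in a wedge}

For a planar path $(s^1,s^2)$ started at $0$ and a point $z$ with $z_2\ge0$, define $R_t=(X_t,Y_t)$ and $\tau$ by
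\begin{equation}\label{reflect}
X_t:=z_1+s^1_t-L_t,\quad Y_t:=z_2+s^2_t+L_t,\quad L_t:=\Big(-z_2-\inf_{r\le t}s^2_r\Big)_+,
\end{equation}
and $\tau:=\inf\{t\ge0:X_t\le0\}$. The map from the path to $R$ is Lipschitz in the uniform norm, and changing $z_1$ only translates $X$. In this subsection the path is a Brownian motion $(B^1,B^2)$ with the covariance of $(S^1,S^2)$. Then $R$ is a Markov process, whose law we denote by $\bP_z$.

The linear map $\Lambda$ sends $(B^1,B^2)$ to a standard complex Brownian motion and the quadrant to the wedge $0\le\arg\le\varphi$. The direction of reflection $\Lambda(-1,1)$ is a positive multiple of $\sigma_1-\sigma_2e^{\mathrm i\varphi}$, whose argument is $-\alpha$. Since $(p-1)\varphi=\alpha$, we get
\[
\partial_2h-\partial_1h=p\operatorname{Im}\big(\Lambda(z)^{p-1}\Lambda(-1,1)\big)=0\quad\mbox{when } z_2=0 .
\]
By It\^o's formula, $h(R_{t\wedge\tau})$ is a martingale. Since $p\varphi=\varphi+\alpha<\pi$, on the quadrant we have
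\begin{equation}\label{hbound}
h(z)\asymp z_1|z|^{p-1},\qquad \partial_1h(z)\asymp|z|^{p-1},\qquad|\nabla h(z)|\lesssim|z|^{p-1}.
\end{equation}
Write $B^1$ as a multiple of $B^2$ plus an independent Brownian motion, and condition on everything except the value of the latter at time $t$, keeping its later increments. This shows that, for every $z$, every interval $I$ and $t'\ge t$,
\begin{equation}\label{conc}
\bP_z\Big(\inf_{t\le r\le t'}X_r\in I\Big)\lesssim|I|/\sqrt t .
\end{equation}

\begin{lemma}\label{BM}
For $z_1>0$ and $t>0$, $\bP_z(\tau>t)\lesssim h(z)t^{-p/2}$. There is a measure $\mu$ on $(0,\infty)\times[0,\infty)$, with finite moments and $\mu(h)=1$, such that for every continuous $f$ of polynomial growth,
\[
\mu_z(f):=\frac{\bE_z(f(R_1);\tau>1)}{h(z)}\longrightarrow\mu(f)\quad\mbox{as } z\to0,\ z_1>0 .
\]
\end{lemma}
\textbf{Proof:} Split according to whether $X_t\le\delta\sqrt t$. By \eqref{conc}, the Markov property at $t/2$, and $h(z)\gtrsim z_1^p$,
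\[
\bP_z(\tau>t)\le C\delta\,\bP_z(\tau>t/2)+C(\delta\sqrt t)^{-p}h(z).
\]
For small fixed $\delta$, the function $\pi(t)=t^{p/2}\bP_z(\tau>t)$ thus satisfies $\pi(t)\le\pi(t/2)/2+C'h(z)$. Since $\pi(0+)=0$, iteration gives the first claim.

The increment of $R$ over $[t,2t]$ is at most a constant times the oscillation of $(B^1,B^2)$ there, which is independent of $\{\tau>t\}$. For $q>p$ and $|z|\le1$, Minkowski's inequality over dyadic intervals gives
\begin{equation}\label{mink}
\big\||R_1|1_{\{\tau>1\}}\big\|_q\lesssim h(z)^{1/q}\Big(1+\sum_{j\ge1}2^{-j/2}2^{jp/(2q)}\Big)\lesssim h(z)^{1/q}.
\end{equation}
So the measures $\mu_z$ have bounded moments. By \eqref{conc}, they give mass $O(w)$ to the set where the first coordinate is at most $w$. Also $\mu_z(h)=1$. It therefore suffices to show that $\mu_z(hg)=\bE^h_zg(R_1)$ converges for each continuous $g$ with compact support in $\{z_1>0\}$. Here $\bP^h_z$ is the Doob transform of the killed process by $h$.

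Let $T_r$ be the first time that $|\Lambda(R)|=r$. For $|\Lambda(z)|\le r$, the first claim gives
\begin{equation}\label{Tr}
\bP_z^h(T_r>t)\le r^p\,\bP_z(\tau>t)/h(z)\lesssim r^pt^{-p/2}.
\end{equation}
Under $\bP^h_z$, after the time change $\int|\Lambda(R_t)|^{-2}dt$, the angle $\theta=\arg\Lambda(R)$ is a Brownian motion with drift $p\cot(p\theta)$, reflected at $\varphi$. The process $\log|\Lambda(R)|$ is the sum of an independent Brownian motion with drift $p$ and a constant multiple of the local time of $\theta$ at $\varphi$. The drift of $\theta$ is positive on $(0,\varphi/2]$ and bounded on $[\varphi/2,\varphi]$. Hence, from any point with $|\Lambda|=1$, with probability bounded below, $\theta$ reaches $\varphi/2$ while $|\Lambda|$ stays in $[2/3,3/2]$. From there, by Harnack's inequality in the interior of the wedge, the law of the angle at $T_2$ dominates a fixed non-zero measure.

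By scaling, the angles at the times $T_{2^jr}$ form a homogeneous Markov chain, and we have just checked Doeblin's condition. So for each $r$ the law of $R_{T_r}$ converges in total variation as $z\to0$, and therefore $\bE^h_zg(R_{T_r+1})$ converges. The drift under $\bP^h$ is bounded near the support of $g$. With \eqref{Tr}, this shows that $\bE_z^h|g(R_{T_r+1})-g(R_1)|\to0$ as $r\to0$, uniformly in $|\Lambda(z)|\le r$. The claim follows.
\hfill$\Box$

\subsection{Estimates for the reflected random walk}

From now on, $R$ and $\tau$ under $\bP_z$ are defined by \eqref{reflect} from the walk $(S^1,S^2)$, in discrete time. This subsection only uses that the steps are centered, with non-singular covariance and exponential moments.

\begin{lemma}\label{RW}
The limit $U(z):=\lim_n\bE_z(h(R_n);\tau>n)$ exists and satisfies $U(z)=\bE_z(U(R_1);\tau>1)$. Fix $\eps>0$.

(i) $\bP_z(\tau>n)\lesssim(1+|z|)^pn^{-p/2}$ and $|U(z)-h(z)|\lesssim(1+|z|)^{p-1+\eps}$.

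(ii) If $n\le n'\le2n$ and $w\ge n^\eps$, then
\[
\bP_z\Big(\tau>n,\ 0\le\min_{n\le j\le n'}X_j\le w\Big)\lesssim\frac w{\sqrt n}\,\bP_z(\tau>n/2).
\]

(iii) For fixed $z$ and continuous $f$ of polynomial growth,
\[
n^{p/2}\bE_z\big(f(R_n/\sqrt n);\tau>n\big)\to U(z)\mu(f).
\]
\end{lemma}
\textbf{Proof:} Part (ii) follows from the Markov property at $\lfloor n/2\rfloor$, (E) and \eqref{conc}.

In the coupling (E), outside a negligible event, survival of the walk from $z$ is sandwiched between survival of the Brownian processes from $z\mp Cn^\eps\mathbf e$. The Brownian martingale and \eqref{hbound} therefore give, for $m\le n$ and $|z|\le n$,
\begin{equation}\label{compare}
\big|\bE_z(h(R_m);\tau>m)-h(z)\big|\lesssim n^\eps(|z|+\sqrt n)^{p-1}.
\end{equation}
Put $e_n=\bE_z(h(R_n);\tau>n)$ and $\pi_n=n^{p/2}\bP_z(\tau>n)$. If $n\ge|z|^2$, the event $|R_n|>\sqrt n\log^2n$ is negligible. So the Markov property and \eqref{compare}, with a smaller $\eps$, give
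\begin{equation}\label{en}
|e_{n'}-e_n|\lesssim n^{\eps-1/2}(\pi_n+1),\qquad n\le n'\le2n .
\end{equation}
As in Lemma \ref{BM}, part (ii) gives constants $n_0,C_1$ such that $\pi_{2n}\le\pi_n/2+C_1e_{2n}$ for $n\ge n_0$. Hence, for $n\ge n_*:=n_0\vee\lceil|z|^2\rceil$, the quantity $1+\max(e_n,\pi_n/(2C_1))$ grows by a factor at most $1+Cn^{\eps-1/2}$ when $n$ is doubled. At $n_*$ it is $O((1+|z|)^p)$. We may assume $\eps<1/2$, so $e_n+\pi_n\lesssim(1+|z|)^p$ for all $n$.

Summing \eqref{en} over dyadic $n\ge n_*$ and using \eqref{compare} at $n_*$, we see that $U$ exists and that (i) holds, with $2\eps$ in place of $\eps$. Harmonicity follows by dominated convergence.

The argument for \eqref{mink} now gives, for fixed $z$,
\begin{equation}\label{moments}
\bE_z(|R_n|^q;\tau>n)\lesssim n^{(q-p)/2}
\end{equation}
for $q>p$, and then for all $q\ge0$ by H\"older's inequality. It thus suffices to prove (iii) for $f$ bounded, Lipschitz and non-negative.

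Let $m=\lfloor\sqrt n\rfloor$. The event $|R_m|>n^{1/3}$ is negligible. For $|z'|\le n^{1/3}$, Lemma \ref{BM}, Brownian scaling and (E) show that
\[
n^{p/2}\bE_{z'}\big(f(R_{n-m}/\sqrt n);\tau>n-m\big)
\]
lies between the two numbers $(\mu(f)+o(1))h(z'\pm Cn^{1/8}\mathbf e)+o(1)$, uniformly in $z'$. By \eqref{hbound} and \eqref{moments},
\[
\bE_z\big(h(R_m\pm Cn^{1/8}\mathbf e);\tau>m\big)=e_m+O(n^{1/8}m^{-1/2})\to U(z).
\]
The Markov property at time $m$ gives (iii).
\hfill$\Box$

\medskip
By (i) and \eqref{hbound}, $U(K\mathbf e)>0$ for large $K$. For $2\le s\le n$, define
\[
G_{s,n}:=\big\{X_j\ge j^{1/4}\mbox{ and }\Delta_j^*\le\log^2j\mbox{ for all } s\le j\le n\big\}.
\]

\begin{lemma}\label{repulsion}
For $2\le s\le n$, $\bP_z(\tau>n,\,G_{s,n}^c)\lesssim(1+|z|)^{p+1}s^{-1/8}n^{-p/2}$.
\end{lemma}
\textbf{Proof:} By Lemma \ref{RW} (i), we may assume $s\ge|z|^2$. Let $m=2^ks\le n$ and $m'=2m\wedge n$. Given the first $m'$ steps, the probability of surviving until $n$ is $O((|R_{m'}|+\sqrt m)^pn^{-p/2})$. The events $\Delta^*_{m'}>\log^2m$ and $|R_{m'}|>\sqrt m\log^2m$ have probability $O(m^{-q})$ for every $q$. By Lemma \ref{RW} (i) and (ii),
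\[
\bP_z\Big(\tau>m',\ \min_{m\le j\le m'}X_j\le(2m)^{1/4}\Big)\lesssim(1+|z|)^pm^{-p/2-1/4}.
\]
So a violation in $[m,m']$ contributes $O((1+|z|)^pm^{-1/4}(\log m)^{2p}n^{-p/2})$. Sum over $k$.
\hfill$\Box$

\subsection{Moment estimates for the truncated martingales}

Let $K\ge1$. A particle $x$ is \emph{alive} if $K+X(x_j)>0$ for all $j\le|x|$. It is \emph{killed} if it is not alive but its parent is. Let $\mathcal B^K$ be the set of sites containing a killed particle. Put $\Omega_K:=\{\mathcal B^K=\emptyset\}$, and let $\Omega_{K,n}\in\F_n$ be the event that no particle is killed up to generation $n$. Along the spine, $R$ is started from $K\mathbf e$ and we write $\bP$ for its law. Then $w_n$ is alive if and only if $\tau>n$, and
\begin{equation}\label{SX}
K+S^1_j+S^2_i\ge X_j,\qquad i\le j .
\end{equation}

\begin{lemma}\label{barrier}
$\E\,\#\mathcal B^K\lesssim K^pe^{-K}$. In particular, $\P(\Omega_K)\to1$ as $K\to\infty$.
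\end{lemma}
\textbf{Proof:} Let $x$ be killed, and let $y$ be the first particle on its ancestral line at which $V_2$ attains its minimum over that line. Either $y$ is the initial particle, or it is a strict record of $V_2$ and its parent is alive. The site of $x$ is the first site on its line, from the site of $y$ onwards, at which $V_1\le-K-V_2(y)$.

Given $\F_{|y|}$, the many-to-one formula for $V_1$ shows that the sum of $e^{-V_1}$ over all such first passage sites has mean at most $e^{-V_1(y)}$. Their expected number is thus at most $e^{-K-V(y)}$. By \eqref{mto},
\[
\E\,\#\mathcal B^K\le e^{-K}\Big(1+\sum_{i\ge1}\bP\big(\tau\ge i,\ S^2_i<\min_{i'<i}S^2_{i'}\big)\Big).
\]
Use Lemma \ref{RW} (i) on the first half of the steps. On the reversed second half, use that a centered walk with finite variance stays negative for $k$ steps with probability $O(k^{-1/2})$. The $i$th term is then $O(K^pi^{-p/2-1/2})$, which is summable because $p>1$.
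\hfill$\Box$

\medskip
Define
\[
H_n^K:=\sum_{x\in\N(n),\ \rm alive}U(R(x)+K\mathbf e)e^{-V(x)},\qquad
\Gamma_n^K:=n^{p/2}\sum_{x\in\N(n),\ \rm alive}e^{-V(x)} .
\]
We write $H_n^K(u)$ and $\Gamma^K_n(u)$ for the sums restricted to the subtree of the site $u$. By Lemma \ref{RW}, $H_n^K$ and $H^K_n(u)$ are non-negative martingales. Denote their limits by $H^K_\infty$ and $H^K_\infty(u)$. Given $\F_s$, the processes in the subtrees of distinct \emph{sites} of depth $s$ are independent.

\begin{lemma}\label{trunc}
Let $K\ge1$, $k\in\R$ and $2\le s\le n$. There is a constant $C_K$ such that
\begin{align}
\E\sum_{|u|=s}\Gamma^K_n(u)\big(1\wedge\Gamma^K_n(u)\big)&\le C_Ks^{-1/8},\label{K1}\\
\E\big(\Gamma_n^K(1\wedge e^{-k}\Gamma_n^K)\big)&\lesssim K^{2p+1}\big(s^{-1/8}+e^{K-k+3\log^2s}\big).\label{K2}
\end{align}
\end{lemma}
\textbf{Proof:} Let $y\in\mathcal C_{i,j}$ be alive. Then $|R(y)+K\mathbf e|\le K+|V(y)|$. By Lemma \ref{RW}, its descendants contribute to $\Gamma_n^K$, and also to $H_n^K$, a conditional mean of at most
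\[
C(j+1)^{p/2}(K+|V(y)|)^pe^{-V(y)} .
\]
(For $j+1>n/2$, bound the survival probability by $1$.) Lemma \ref{twopoint} and \eqref{SX} give
\begin{equation}\label{Sigma}
\E_\Q\big(\Gamma^K_n(u_l)+H^K_n(u_l)\,\big|\,\mathcal G\big)\lesssim\Sigma_{l,n}:=K^p\sum_{j=l}^n(j+1)^{2p+1}e^{2\Delta_j^*+K-X_j}.
\end{equation}
On $G_{s,n}\cap\{\tau>n\}$ we have $\Sigma_{s,n}\lesssim K^pe^K/s$ and $\Sigma_{0,n}\lesssim K^pe^{K+3\log^2s}$. The left sides of \eqref{K1} and \eqref{K2} equal
\[
n^{p/2}\E_\Q\big(1\wedge\Gamma_n^K(u_s);\tau>n\big)\quad\mbox{and}\quad n^{p/2}\E_\Q\big(1\wedge e^{-k}\Gamma_n^K;\tau>n\big).
\]
Apply Lemma \ref{RW} (i) on $G_{s,n}$ and Lemma \ref{repulsion} on its complement.
\hfill$\Box$

\section{Proof of Theorem \ref{thm1}}\label{s4}

Let $\Gamma_u$ be independent non-negative variables, and put $\eps=\sum_u\E(\Gamma_u(1\wedge\Gamma_u))$. Truncating at $1$ and using a variance bound, we get
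\begin{equation}\label{L1}
\E\Big|\sum_u(\Gamma_u-\E\Gamma_u)\Big|\le\sqrt\eps+2\eps .
\end{equation}
Fix $K$ and a continuous $f$ with $0\le f\le1$. Let $\Gamma_n^{K,f}$ be the sum $\Gamma_n^K$ with the extra factor $f((R(x)+K\mathbf e)/\sqrt n)$ in each term. By Lemma \ref{RW} and dominated convergence, $\E(\Gamma_n^{K,f}|\F_s)\to\mu(f)H_s^K$ in $L^1$. Apply \eqref{L1} given $\F_s$, and then \eqref{K1}:
\[
\limsup_{n\to\infty}\E\big|\Gamma_n^{K,f}-\mu(f)H^K_s\big|\le C_K's^{-1/16}.
\]
Taking $f=1$ shows that $(H_s^K)_s$ is Cauchy in $L^1$. Hence
\begin{equation}\label{conv}
H_n^K\to H_\infty^K\quad\mbox{and}\quad\Gamma_n^{K,f}\to\mu(f)H^K_\infty\quad\mbox{in }L^1 .
\end{equation}
The same proof applies to the sums over the subtree of a fixed site.

Since $\Gamma^K_n$ is non-decreasing in $K$, so is $H^K_\infty$. Let $H_\infty:=\lim_KH^K_\infty$. On $\Omega_K$ we have $\Gamma_n^{K'}=n^{p/2}W_n$ for all $K'\ge K$, so $H_\infty=H^K_\infty<\infty$ there. Lemma \ref{barrier} and \eqref{conv} now give the asserted convergence for $f=1$ and for $f$ with compact support; in the latter case the shift $K\mathbf e/\sqrt n$ is harmless. The bound \eqref{moments} extends it to $f$ of polynomial growth. The three special cases follow by homogeneity.

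It remains to prove positivity. For a particle $x$, let $H_\infty(x)$ be the copy of $H_\infty$ built from the descendants of $x$, with positions measured from $V(x)$. For a site $u$, put
\[
H_\infty(u):=\sum_{x\ {\rm at}\ u}e^{-V(x)}H_\infty(x).
\]
This is the limit of the contribution of the subtree of $u$ to $n^{p/2}W_n/\mu(1)$, so $H_\infty=\sum_{|u|=n}H_\infty(u)$. Every site contains a particle, and copies at distinct sites of the same depth are independent. Thus $q=\P(H_\infty=0)$ satisfies $q\le q^d$. Since $\E H^K_\infty=U(K\mathbf e)>0$ for large $K$, we have $q<1$, and so $q=0$.
\hfill$\Box$

\medskip
We record two consequences. First, $H^K_\infty(u)\le H_\infty(u)$, with equality unless $\mathcal B^K$ contains $u$, an ancestor of $u$ or a descendant of $u$. Second, apply Fatou's lemma and Jensen's inequality to \eqref{K1}, with the convex function $t^2/(1+t)\le t(1\wedge t)$. This gives
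\begin{equation}\label{max}
\max_{|u|=s}H_s^K(u)\to0\quad\mbox{in probability as } s\to\infty .
\end{equation}

\section{Proof of Theorem \ref{thm2}}\label{s5}

For $k\in\R$ and $t\ge0$, let $g_k(t):=e^k(1-\exp\{-e^{-k}t\})$. This function is non-decreasing in $k$ and in $t$, subadditive in $t$, and $1$-Lipschitz in $t$. It satisfies
\[
t-t(1\wedge e^{-k}t)\le g_k(t)\le t\wedge e^k,\qquad g_k(e^{-v}t)=e^{-v}g_{k+v}(t).
\]
Fix $\eta>0$ with $2\eta(p+2)<1/4$. Put $T:=\lceil n^\eta\rceil$, $b:=\lfloor T^{1/4}\rfloor$ and
\[
\Psi_n(k):=\sum_{|u|=n}\E\big(g_k(H_\infty(u))\big|\F_n\big),\qquad\overline\Psi_n(k):=\E\big(\Psi_{n+T}(k)\big|\F_n\big).
\]
We show that $\overline\Psi_n$ is nearly affine on $[-2b,2b]$, that it is close to $\Psi_n$, and that its slope can be computed between $b$ and $2b$.

\subsection{Smoothing}

\begin{lemma}\label{smooth}
There are random variables $J_n\ge0$ such that, for each fixed $a>0$ and uniformly in $|k|\le2b$,
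\[
\overline\Psi_n(k+a)-\overline\Psi_n(k)=(a+o(1))J_n+o_P(n^{-2}).
\]
\end{lemma}
\textbf{Proof:} Moving a constant from $\xi$ to $\omega$, we may assume $\E(\xi e^{-\xi})=0$. Let $\tilde S$ be the centered non-lattice walk whose step is $\xi$ biased by $e^{-\xi}$. For $|u|=n+T$, let $\xi(u)$ be the sum of the last $T$ values of $\xi$ on the line of $u$. By {\bf(A4)}, $\xi(u)$ is independent of $\F_n$ and $e^{\xi(u)}H_\infty(u)$ jointly. Hence
\[
\overline\Psi_n(k)=\bE\,\widetilde\Psi(k+\tilde S_T),\qquad
\widetilde\Psi(y):=(\E e^{-\xi})^T\sum_{|u|=n+T}\E\big(g_y(e^{\xi(u)}H_\infty(u))\big|\F_n\big),
\]
where $\bE$ averages over $\tilde S_T$ only. The function $\widetilde\Psi$ is non-negative, continuous and non-decreasing.

With $K=1+y_+$, Lemma \ref{barrier} gives
\[
\E g_y(H_\infty)\le U(K\mathbf e)+e^y\P(\Omega_K^c)\lesssim(1+|y|)^p .
\]
By subadditivity and \eqref{mto}, $\E\widetilde\Psi(y)\lesssim(n+|y|)^p$. Now
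\[
\overline\Psi_n(k+a)-\overline\Psi_n(k)=\int\bP\big(\tilde S_T\in[y-k-a,y-k)\big)\,\widetilde\Psi(dy).
\]
For $|y|\le T^{3/5}$, (S) shows that the integrand is $(a+o(1))\phi_T(y)$, because $bT^{3/5}=o(T)$. For $|y|>T^{3/5}$ and large $n$, it is at most $\bP(|\tilde S_T|\ge|y|/2)\le Ce^{-c|y|^{1/3}}$. This bound does not depend on $k$, and its integral over that region has mean $O(n^{-q})$ for every $q$. Take $J_n:=\int_{|y|\le T^{3/5}}\phi_T\,d\widetilde\Psi$.
\hfill$\Box$

\subsection{Comparison with the Laplace transform}

\begin{lemma}\label{close}
For every deterministic sequence $k=k(n)$ with $|k|\le2b$,
\[
\overline\Psi_n(k)-\Psi_n(k)=o_P(n^{-1/2}).
\]
For fixed $\lambda>0$ and $k_\lambda:=-\log(\lambda\sqrt n)$,
\begin{equation}\label{laplace}
-\log\E\big(e^{-\lambda\sqrt nH_\infty}\big|\F_n\big)=\lambda\sqrt n\,\Psi_n(k_\lambda)+o_P(1).
\end{equation}
\end{lemma}
\textbf{Proof:} Let $K=T^2$. We first show that for $n'\in\{n,n+T\}$,
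\begin{equation}\label{short}
\E\sum_{|u|=n}H^K_{n'}(u)\big(1\wedge e^{-k}H^K_{n'}(u)\big)=o(n^{-1/2}).
\end{equation}
By \eqref{Sigma}, the left side is at most a constant times
\[
\bE\big(U(R_{n'})(1\wedge e^{-k}\Sigma_{n,n'});\tau>n'\big).
\]
Discard the negligible events $\Delta_{n'}^*>\log^2n$ and $|R_{n'}|>\sqrt n\log^2n$.

If $X_{n'}>3K$, then $X_j>3K-T\log^2n>2K$ for $n\le j\le n'$. So $e^{-k}\Sigma_{n,n'}\le e^{-K/2}$ for large $n$. If $X_{n'}\le3K$, then $U(R_{n'})\lesssim Kn^{(p-1)/2+1/4}$ by \eqref{hbound} and Lemma \ref{RW} (i). By Lemma \ref{RW} (ii), this case has probability $O(K^{p+1}n^{-(p+1)/2})$. It contributes $O(K^{p+2}n^{-3/4})=o(n^{-1/2})$, which proves \eqref{short}.

Subadditivity gives $\overline\Psi_n\ge\Psi_n$. On $\Omega_{K,n}$, whose probability tends to $1$, replacing $H_\infty(u)$ by $H^K_\infty(u)$ in the definitions changes $\Psi_n(k)$ and $\overline\Psi_n(k)$ by at most
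\[
e^kd^T\,\E(\#\mathcal B^K|\F_n)=o_P(n^{-1}).
\]
For non-negative numbers $t_i$,
\[
\sum_ig_k(t_i)-g_k\Big(\sum_it_i\Big)\le\sum_it_i\Big(1\wedge e^{-k}\sum_{j\ne i}t_j\Big).
\]
Indeed, take independent events of probabilities $e^{-k}g_k(t_i)$. The left side is $e^k$ times the mean of $(\nu-1)_+$, where $\nu$ is the number of events that occur, and $(\nu-1)_+\le\nu1_{\{\nu\ge2\}}$.

Apply this to the numbers $H^K_\infty(u')$, where $u'$ runs over the descendants at depth $n+T$ of a site $u$ of depth $n$. They are independent given $\F_{n+T}$. By Jensen's inequality, the conditional mean of the right side is at most $H^K_{n+T}(u)(1\wedge e^{-k}H^K_{n+T}(u))$. The first claim now follows from \eqref{short}.

For the second, let $k=k_\lambda$ and $q_u=e^{-k}\E(g_k(H_\infty(u))|\F_n)$. Then
\[
\E\big(e^{-\lambda\sqrt nH_\infty}\big|\F_n\big)=\prod_{|u|=n}(1-q_u),\qquad\sum_{|u|=n}q_u=\lambda\sqrt n\,\Psi_n(k).
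\]
On $\Omega_{K,n}$,
\[
\sum_uq_u^2\le2e^{-k}\sum_uH_n^K(u)\big(1\wedge e^{-k}H_n^K(u)\big)+2\E(\#\mathcal B^K|\F_n).
\]
This is $o_P(1)$ by \eqref{short} and Lemma \ref{barrier}, and \eqref{laplace} follows.
\hfill$\Box$

\subsection{Identification of the slope}

\begin{lemma}\label{slope}
For $k\in\{b,2b\}$, $\Psi_n(k)=H_n+c_0H_\infty kn^{-1/2}+o_P(bn^{-1/2})$.
\end{lemma}
\textbf{Proof:} Let $\delta=\sqrt b$. On $\Omega_{k+\delta,n}$,
\[
\Psi_n(k)\le H_n^{k+\delta}+e^k\E(\#\mathcal B^{k+\delta}|\F_n)=H_n^{k+\delta}+o_P(n^{-1}).
\]
By subadditivity,
\[
\Psi_n(k)\ge\E\big(g_k(H_\infty^{k-\delta})\big|\F_n\big)\ge H_n^{k-\delta}-\E\big(H_\infty^{k-\delta}(1\wedge e^{-k}H_\infty^{k-\delta})\big|\F_n\big).
\]
By \eqref{conv}, Fatou's lemma and \eqref{K2} with $s=n^{16}$, the last term has mean $o(n^{-1})$.

It remains to estimate $H_n^{k'}$ for $k'=k\pm\delta$. Fix $K_0$ and work on $\Omega_{K_0}$, where all particles are alive for large $n$. Let $\vartheta=1\wedge(p-1)$ and fix $\eps<\eta/4$. For $z_1>-K_0$, Lemma \ref{RW} (i) and Taylor's formula give
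\[
\big|U(z+k'\mathbf e)-h(z)-k'\partial_1h(z)\big|\lesssim(b+|z|)^{p-1+\eps}+b^{1+\vartheta}(b+|z|)^{p-1-\vartheta}.
\]
Put $z=R(x)$, multiply by $e^{-V(x)}$, sum over $x\in\N(n)$ and apply Theorem \ref{thm1}. We obtain
\[
H_n^{k'}=H_n+k'n^{-1/2}\big(c_0H_\infty+o_P(1)\big)+O_P\big(n^{(\eps-1)/2}+(b/\sqrt n)^{1+\vartheta}\big).
\]
The error is $o_P(bn^{-1/2})$. Let $K_0\to\infty$.
\hfill$\Box$

\medskip
\textbf{Proof of Theorem \ref{thm2}:} Sum Lemma \ref{smooth}, with $a=1$, over $k=b,\dots,2b-1$, and compare with Lemmas \ref{close} and \ref{slope}. This gives $\sqrt nJ_n\to c_0H_\infty$ in probability. Lemmas \ref{smooth} and \ref{close} then give
\[
\sqrt n\big(\Psi_n(k_\lambda)-\Psi_n(k_1)\big)\to-c_0H_\infty\log\lambda .
\]
They also give $\Psi_n(b)-\Psi_n(k_1)=O_P(bn^{-1/2})$. By \eqref{laplace} and Lemma \ref{slope}, $A_{n,n}-H_n=O_P(bn^{-1/2})$. Since $\eta$ may be arbitrarily small, this proves the last assertion of the theorem.

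By \eqref{laplace}, for each $\lambda>0$,
\[
\Phi_n(\lambda):=\E\big(e^{-\lambda\sqrt n(H_\infty-A_{n,n})}\big|\F_n\big)\to\exp\{c_0H_\infty\lambda\log\lambda\}\quad\mbox{in probability}.
\]
By convexity the convergence is locally uniform in $\lambda$. Put $m_k=\lceil a_kn\rceil$, $\rho_k=\sqrt{n/m_k}$ and $\Theta_k=\sqrt n(H_\infty-A_{m_k,n})$. Then
\[
\E\big(e^{-\lambda\Theta_k}\big|\F_{m_k}\big)=\frac{\Phi_{m_k}(\lambda\rho_k)}{\Phi_{m_k}(\rho_k)^\lambda}\to\exp\big\{c_0H_\infty a_k^{-1/2}\lambda\log\lambda\big\}.
\]
If the Laplace transforms of probability laws on $\R$ converge on an open interval to that of a probability law, then the laws converge weakly \cite{MRS}. We apply this along almost surely convergent subsequences. Writing $\E e^{\mathrm it\mathcal X_1}=e^{-\chi(t)}$, we get
\[
\E\big(e^{\mathrm it\Theta_k}\big|\F_{m_k}\big)-\exp\big\{-c_0H_na_k^{-1/2}\chi(t)\big\}\to0\quad\mbox{in probability}.
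\]
The exponential is $\F_n$-measurable and has a non-zero limit, and $\Theta_k-\Theta_{k+1}$ is $\F_{m_{k+1}}$-measurable. Conditioning $e^{\mathrm it\Theta_k}$ first on $\F_{m_{k+1}}$ and dividing, we obtain
\[
\E\big(e^{\mathrm it(\Theta_k-\Theta_{k+1})}\big|\F_{m_k}\big)-\exp\big\{-c_0H_n(a_k^{-1/2}-a_{k+1}^{-1/2})\chi(t)\big\}\to0 .
\]
Successive conditioning now shows that the characteristic function of $(\Theta_1,\dots,\Theta_r)$ given $\F_n$ converges in probability to the required limit.
\hfill$\Box$

\section{Proof of Theorem \ref{thm3}}\label{s6}

Fix $K\ge1$, $a\in\R$ and an integer $L\ge1$. Put $\gamma_n:=\kappa\log n+a$, $n_1:=\lfloor n/3\rfloor$ and $n_2:=n-n_1$.

\subsection{Time reversal}

Let $\hat R=(\hat X,\hat Y)$ and $\hat\tau$ be defined by \eqref{reflect} from the point $L\mathbf e$ and the walk $r\mapsto(S^2_{n-r}-S^2_n,\,S^1_{n-r}-S^1_n)$. Explicitly,
\[
\hat X_r=L+\min_{n-r\le j\le n}(S^1_j+S^2_{n-r})-S_n,\qquad\hat Y_r=S^1_{n-r}-\min_{n-r\le j\le n}S^1_j .
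\]
Lemmas \ref{RW} and \ref{repulsion} apply to this walk, with objects $\hat U,\hat\mu,\hat G$. Its triangle has $\sigma_1$ and $\sigma_2$ exchanged, so its exponent is $\hat p=1+(\pi-\varphi-\alpha)/\varphi$. Therefore
\[
p+\hat p+1=2\kappa .
\]
If $E$ depends on the steps up to $n_1$ and $\hat E$ on the steps after $n_2$, then (S) applied to the remaining steps gives
\begin{equation}\label{three}
\bP\big(E,\hat E,\ S_n\in[y,y+1]\big)\lesssim n^{-1/2}\bP(E)\bP(\hat E),\qquad y\in\R .
\end{equation}
Let
\[
\mathcal E:=\{\tau>n,\ \hat\tau>n_1,\ \gamma_n-L<S_n\le\gamma_n\},\qquad
\Xi:=\min_{n_1\le j\le n_2}X_j\wedge(X_{n_2}-\hat Y_{n_1}).
\]
Note that
\begin{equation}\label{cross}
K+S^1_j+S^2_i\ge\Xi\quad\mbox{whenever } i\le j,\ j\ge n_1,\ i\le n_2 .
\end{equation}
A particle of generation $n$ is \emph{good} if its path satisfies $\mathcal E$.

\begin{lemma}\label{bridge}
There is $c_*>0$ with the following property. Fix $s$ and $\ell$, and let $F$ be an event, not depending on $n$ when read from the end, which is determined by the last $\ell$ steps and independent randomness. Then, almost surely,
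\[
\bE\big(e^{S_n};\mathcal E\cap F\,\big|\,\mbox{first $s$ steps}\big)\to c_*(1-e^{-L})e^a\,U(R_s)1_{\{\tau>s\}}\,\bE\big(\hat U(\hat R_\ell);\hat\tau>\ell,F\big).
\]
Moreover, $\bP(\mathcal E,\ \Xi\le n^{1/3})=o(n^{-\kappa})$.
\end{lemma}
\textbf{Proof:} Let $n$ be large. On $\{\hat\tau>n_1,S_n>\gamma_n-L\}$, we have $K+S^1_j+S^2_i>0$ for $n_2\le i\le j$. So in $\mathcal E$ we may replace $\{\tau>n\}$ by $\{\tau>n_1,\Xi>0\}$.

Condition on the first and the last $n_1$ steps, and suppose that $R_{n_1}/\sqrt{n_1}\to z$ and $\hat R_{n_1}/\sqrt{n_1}\to\hat z$, with $z_1,\hat z_1>0$. For a bounded interval $I$, the event $S_n-\gamma_n\in I$ confines $S_{n_2}-S_{n_1}$ to an interval of length $|I|$ located at $\sqrt{n_1}(\beta+o(1))$, where $\beta=\hat z_1+\hat z_2-z_1-z_2$.

Given this event, the rescaled middle part of the walk converges weakly to $(B^1,B^2)$ on $[0,1]$ conditioned on $B^1_1+B^2_1=\beta$. On $[0,1-\eps]$, this follows from Donsker's theorem and (S). The oscillation on $[1-\eps,1]$ is controlled by applying the uniform bound in (S) to the first half of the middle steps.

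The rescaled $\Xi$ converges to
\[
\Xi_\infty:=\inf_{t\le1}X_t\wedge(X_1-\hat z_2),
\]
where $X$ is started from $z$. This is a continuous concave functional of the conditioned Gaussian path. It equals $z_1\wedge\hat z_1>0$ on the linear path with $B^2_1=-z_2$ and $B^1_1=\hat z_1+\hat z_2-z_1$, which is in the support. Gaussian measures are log-concave, so $t\mapsto\log\bP(\Xi_\infty\ge t)$ is concave, and it is finite near $0$. It is therefore continuous at $0$. Thus $\bP(\Xi_\infty=0)=0$ and $\bP(\Xi_\infty>0)>0$.

It follows that $\sqrt{n_1}$ times the conditional probability of $\{\Xi>0,\,S_n-\gamma_n\in I\}$ converges to $|I|\Upsilon(z,\hat z)$, for a function $\Upsilon>0$. The limit is the same with $\Xi>n^{1/3}$. These quantities are uniformly bounded by (S). Integrate them against the laws of the two outer parts, using Lemma \ref{RW} (iii) and the Markov property at $s$ and at $\ell$. Approximating $e^{S_n-\gamma_n}$ by step functions gives the lemma with $c_*=3^\kappa\iint\Upsilon\,d\mu\,d\hat\mu$.
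\hfill$\Box$

\subsection{Localization of the low particles}

\begin{lemma}\label{local}
For fixed $K$ and $a$,
\[
\lim_{L\to\infty}\limsup_{n\to\infty}\P\big(\mbox{some alive $x\in\N(n)$ with $V(x)\le\gamma_n$ is not good}\big)=0 .
\]
\end{lemma}
\textbf{Proof:} For such a particle, let
\[
J(x):=\min_{n_2\le i\le j\le n}\big(V_1(x_j)+V_2(x_i)\big).
\]
Then $-K<J(x)\le\gamma_n-L$. So $J(x)\in(\gamma_n-q-1,\gamma_n-q]$ for an integer $q$ with $L\le q\le\gamma_n+K$. Fix $\nu>0$ with $\nu\kappa<1$ and $\nu(2+\hat p)<1$, and put $r_q=\lceil e^{\nu q}\rceil=o(n)$. Let $(i,j)$ attain the minimum.

\emph{Case 1: $n-i\ge r_q$.} We have $V(x)\in(\gamma_n-v-1,\gamma_n-v]$ for an integer $v\in[0,q]$. Start the reversed process from $(q-v+1)\mathbf e$. It survives $n_1$ steps, and $\hat X_{n-i}<2$. For large $L$, this violates $\hat G_{r_q,n_1}$. By \eqref{mto}, \eqref{three} and Lemma \ref{repulsion}, the expected number of these particles is $O(q^{\hat p+2}e^{-\nu q/8})$.

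\emph{Case 2: $n-i<r_q$.} Here we count pairs $(y,u)$, where $y=x_i$ and $u$ is the site of $x_j$. Given $\F_i$, apply the many-to-one formula for $V_1$ to the sites descending from the site of $y$. Then apply \eqref{mto}. The expected number of pairs is at most $e^{\gamma_n-q}$ times the probability that $\tau>n_1$, that $S^1_j+S^2_i\in(\gamma_n-q-1,\gamma_n-q]$, and that
\[
S^1_{j'}+S^2_{i'}\ge S^1_j+S^2_i\quad\mbox{for } n_2\le i'\le j'\le i .
\]
Given $S^1_j-S^1_i=t$, the last condition implies that the process reversed from time $i$ and started from $(1+|t|)\mathbf e$ survives $i-n_2\ge n_1/2$ steps. As in \eqref{three}, the probability is
\[
O\big(n^{-\kappa}\,\bE(1+|S^1_{j-i}|)^{\hat p}\big)=O\big(n^{-\kappa}r_q^{\hat p}\big).
\]
There are at most $r_q^2$ choices of $(i,j)$, so this case contributes $O(e^{-q}r_q^{2+\hat p})$.

Both bounds are summable over $q$.
\hfill$\Box$

\subsection{Poisson approximation}

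\begin{lemma}\label{pairs}
Fix $K,L,a$. For $s,\ell\ge2$, there is a $\mathcal G$-measurable event $\mathcal E'\subset\mathcal E$ such that
\[
\limsup_{n\to\infty}n^\kappa\bP(\mathcal E\setminus\mathcal E')\lesssim s^{-1/8}+\ell^{-1/8},
\]
and such that on $\mathcal E'$, for large $n$, the following hold.

(i) The mean number, given $\mathcal G$, of good particles coming from the sets $\mathcal C_{i,j}$ with $j\ge s$ and $i<n-\ell$ is $O(s^{-1}+\ell^{-1})$.

(ii) The mean number of all good particles, given $\mathcal G$, is at most a constant depending on $s$ and $\ell$.
\end{lemma}
\textbf{Proof:} Take
\[
\mathcal E':=\mathcal E\cap G_{s,n_1}\cap\hat G_{\ell,n_1}\cap\{\Xi>n^{1/3}\}\cap\{\Delta_n^*\le\log^2n\}.
\]
The bound on $\mathcal E\setminus\mathcal E'$ follows from \eqref{three} and Lemmas \ref{repulsion} and \ref{bridge}.

A particle $y\in\mathcal C_{i,j}$ gives on average at most $e^{\gamma_n-V(y)}$ good particles. If $j<n_1/2$, then \eqref{three} and Lemma \ref{RW} (i) improve this to $C(1+|V(y)|)^pe^{-V(y)}$. We now apply Lemma \ref{twopoint} in three ranges.

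If $s\le j<n_1/2$, then by \eqref{SX} the contribution of $\mathcal C_{i,j}$ is $O(e^{-j^{1/4}/2})$. The sum over this range is $O(s^{-1})$.

If $j\ge n_1/2$ and $i\le n_2$, then $K+S^1_j+S^2_i\ge(n_1/2)^{1/4}$, by \eqref{SX} and \eqref{cross}. The total contribution tends to $0$.

If $n_2<i<n-\ell$, put $r=n-i$. Then $\Delta_{i+1}\le\log^2r$ and
\[
S^1_j+S^2_i\ge S_n+\hat X_r-L\ge\gamma_n-2L+r^{1/4}.
\]
The total contribution is $O\big(\sum_{r>\ell}re^{\log^2r-r^{1/4}}\big)=O(\ell^{-1})$. This proves (i).

The sets with $j<s$ contribute a bounded amount, since $\Delta^*_s\le\log^2s$. Those with $i\ge n-\ell$ give at most $(dN_0)^\ell$ particles. This proves (ii).
\hfill$\Box$

\medskip
\textbf{Proof of Theorem \ref{thm3}:} Call $x\in\N(n)$ \emph{$\ell$-leading} if it minimizes $V$ among the descendants of $x_{n-\ell}$ in generation $n$, with ties broken lexicographically. Let $\mathsf N$ be the number of good $\ell$-leading particles, and $\mathsf N(u)$ the number in the subtree of a site $u$. Under $\Q$, the event that $w_n$ is $\ell$-leading depends only on the last $\ell$ steps and on independent randomness. By Lemma \ref{bridge}, for $|u|=s$,
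\begin{equation}\label{meanN}
\E(\mathsf N(u)|\F_s)\to C_{L,\ell}\,e^aH_s^K(u)\quad\mbox{almost surely},
\end{equation}
where $C_{L,\ell}$ does not depend on $K$, $a$ or $s$. Since $\mathsf N$ is non-increasing in $\ell$ and non-decreasing in $L$, so is $C_{L,\ell}$. Put
\[
C^*:=\lim_{L\to\infty}\lim_{\ell\to\infty}C_{L,\ell}\in[0,\infty].
\]

Distinct $\ell$-leading particles have distinct ancestors in generation $n-\ell$. So the definition of $\Q$ and Lemma \ref{pairs} (i) give, for fixed $K,L,a$,
\[
\limsup_{n\to\infty}\E\sum_{|u|=s}\mathsf N(u)1_{\{\mathsf N(u)\ge2\}}\lesssim s^{-1/8}+\ell^{-1/8}.
\]
The left side controls the error made in replacing $\P(\mathsf N(u)>0|\F_s)$ by $\E(\mathsf N(u)|\F_s)$. Given $\F_s$, the variables $\mathsf N(u)$ are independent. Let $n\to\infty$ and then $s\to\infty$, using \eqref{meanN} and \eqref{max}. We obtain
\begin{equation}\label{poisson}
\limsup_{n\to\infty}\Big|\P(\mathsf N=0,\,\mathcal A)-\E\big(\exp\{-C_{L,\ell}\,e^aH^K_\infty\};\mathcal A\big)\Big|\lesssim\ell^{-1/8}.
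\end{equation}

If $\mathsf N>0$, then $M_n\le\gamma_n$. Conversely, the first minimizer of $V$ in generation $n$ is $\ell$-leading. So $M_n\le\gamma_n$ implies $\mathsf N>0$, except on $\Omega_K^c$ and on the event in Lemma \ref{local}. Letting $\ell\to\infty$, then $L\to\infty$, and then $K\to\infty$ in \eqref{poisson}, we get the formula of the theorem, with $C^*\in[0,\infty]$.

Good particles lie above $\gamma_n-L$. Hence Lemmas \ref{barrier} and \ref{local} give $\liminf_n\P(M_n>\gamma_n-L)>0$ for large $L$. Since $H_\infty>0$, this excludes $C^*=\infty$.

Finally, take $K$ and $L$ so large that $U(K\mathbf e)\hat U(L\mathbf e)>0$. By Lemma \ref{bridge}, $\bP(\mathcal E)\asymp n^{-\kappa}$. Choose $s$ and $\ell$ so that $\bP(\mathcal E')\ge\bP(\mathcal E)/2$ for large $n$. Let $\mathsf N'$ be the number of good particles. By Lemma \ref{pairs} (ii) and Jensen's inequality,
\[
\P(M_n\le\gamma_n)\ge\P(\mathsf N'>0)=\E_\Q\Big(\frac{e^{S_n}}{\mathsf N'};\mathcal E\Big)\gtrsim e^{\gamma_n}\bP(\mathcal E')\gtrsim1 .
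\]
This excludes $C^*=0$.
\hfill$\Box$

\end{document}
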